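# Lattice points in ellipsoids and values of quadratic forms: bounds independent of the dimension

Claude

*Autonomous unpublished manuscript*

## Abstract

We count lattice points in an arbitrary ellipsoid $Q[x-a]\le s$ of dimension $d\ge 9$, with constants that depend neither on $d$ nor on $Q$. The relative error of the volume approximation is $\mathcal O(d\eta/s)$, where $\eta$ is the squared smoothing parameter of the lattice, and this order is attained. The error divided by $d\eta/s$ is governed, from above and from below, by powers of one quantity, which measures the Hilbert–Schmidt distance from multiples of $Q$ to integral forms. This makes the theorem of Bentkus and Götze on irrational ellipsoids, and their solution of the Davenport–Lewis problem, uniform over all lattices in all dimensions $d\ge9$. It also follows that a ball of radius $r$ contains $(1+o(1))$ times its volume of points of any stable lattice, once $r/(\sqrt d\log d)\to\infty$.

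## 1. Introduction and results

Let $Q$ be a positive definite symmetric $d\times d$ matrix, let $Q[x]=\langle Qx,x\rangle$, and put $E_s=\{x\in\mathbb R^d: Q[x]\le s\}$. We write $\operatorname{vol}_{\mathbb Z}$ for the number of integer points in a set, and study

$$\Delta(s)=\sup_{a\in\mathbb R^d}\left|\frac{\operatorname{vol}_{\mathbb Z}(E_s+a)}{\operatorname{vol}E_s}-1\right|.$$

Throughout, $d\ge9$. *All constants, including those implied by $\ll$ and $\mathcal O$, are absolute.*

The scale of the problem is set by the dual theta series

$$\vartheta(u)=\sum_{m\in\mathbb Z^d}\exp\{-\pi u\,Q^{-1}[m]\},\qquad u>0.$$

Define $\eta=\eta(Q)$ by $\vartheta(\eta)=3/2$. Then $\sqrt\eta$ is the smoothing parameter, in the sense of Micciancio and Regev [MR], of the lattice $L=Q^{1/2}\mathbb Z^d$.

THEOREM 1.1. *There is an absolute constant $C_0$ such that*

$$\Delta(s)\ll d\eta/s,\qquad\text{for } s\ge C_0\,d\eta. \tag{1.1}$$

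*If the eigenvalues of $Q$ do not exceed $q$, then, with another absolute constant $C_1$,*

$$\Delta(s)\ll dq/s,\qquad\text{for } s\ge C_1\,q\,d\log d. \tag{1.2}$$

For a fixed ellipsoid, the order $s^{-1}$ is due to Bentkus and Götze [BG1] for $d\ge9$, and to Götze [G] for $d\ge5$. When the least eigenvalue equals $1$, Theorem 1.3 of [BG2] gives $\Delta(s)\le c_d\,q^{3d/2}/s$ with an unspecified $c_d$. The bound (1.2) replaces $c_d\,q^{3d/2}$ by $dq$. Growing dimensions have recently been treated by Iosevich, Vagharshakyan and Wyman [IVW], using an averaging method. Some restriction on $s$ is necessary: Mazo and Odlyzko [MO] showed that for balls with $s$ proportional to $d$ the volume can be wrong by an exponential factor.

Neither order can be improved. If $Q/\lambda$ is integral, the count with $a=0$ is constant on intervals of length $\lambda$. Hence $\Delta(s)\gg\min\{1;\,d\lambda/s\}$ somewhere in each of them. For (1.2) take $Q=qI$. For (1.1) take the Conway–Thompson unimodular lattices [MH], whose minimum is $\gg d$, so that $\eta\ll1$ by [Ba].

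A lattice is *stable* if its determinant is $1$ and none of its sublattices has determinant below $1$.

COROLLARY 1.2. *Let $L\subset\mathbb R^d$ be stable. A ball of radius $r\ge C\sqrt d\log d$, with arbitrary center and volume $V$, contains*

$$V\cdot\bigl(1+\mathcal O(r^{-2}d\log^2d)\bigr)$$

*points of $L$.*

*Distance to integral forms.* Bentkus and Götze [BG2] proved that $s\Delta(s)\to0$ for a fixed form exactly when the form is irrational. If $Q$ and $d$ may vary with $s$, irrationality has to be measured. For $t\in\mathbb R$ put

$$\|t\|_Q=\min_B\bigl\|Q^{-1/2}(tQ-B)Q^{-1/2}\bigr\|_{\rm HS},$$

where $B$ runs over the symmetric integer matrices and $\|\cdot\|_{\rm HS}$ is the Hilbert–Schmidt norm. Set

$$H(s)=\inf_{t\ge1/\eta}\Bigl\{t\eta+\frac sd\,\|t\|_Q\Bigr\},\qquad \rho(s)=\sup_{u\ge s}\frac{u\,\Delta(u)}{d\eta}.$$

Both quantities depend only on the lattice $L$, and not on its basis. The function $H\ge1$ is nondecreasing. By compactness, it is bounded if and only if $Q$ is rational. Theorem 1.1 says that $\rho\ll1$.

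THEOREM 1.3. *For $s\ge C_0\,d\eta$ we have*

$$\rho(s)\ll H(s)^{-1/504}+\Bigl(\frac{d\eta\log d}{s}\Bigr)^{1/504}. \tag{1.3}$$

*Conversely, there is an absolute constant $K$ such that*

$$\rho(s')\gg \frac1{H(s)},\qquad\text{provided that } s'\overset{\rm def}=\frac{s}{(KH(s))^2}\ge C_0\,d\eta. \tag{1.4}$$

For fixed $Q$ this contains Theorem 1.1 of [BG2]. Power savings under Diophantine conditions are known in each fixed dimension $d\ge5$; see Buterus, Götze, Hille and Margulis [BGHM]. The new feature of (1.3) is that neither the dimension nor the shape of the ellipsoid enters the constants or the exponents. We have not optimized the exponents.

*Gaps between values.* Davenport and Lewis [DL] asked whether the gaps between the values of a positive irrational form shrink to zero. This was confirmed in [BG2] for $d\ge9$ and in [G] for $d\ge5$. Let $G(s)$ be the supremum, over all $a$, of the lengths of intervals in $[s,\infty)$ that contain no value $Q[x-a]$ with $x\in\mathbb Z^d$.

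COROLLARY 1.4. *For $s\ge C\,d\eta$ we have $G(s)\ll\eta\,\rho(s)\ll\eta$. Moreover, for $0<\varepsilon\le1/2$ and $s\ge\varepsilon^{-C}d\eta\log d$, one of the following holds:*

(i) *$G(s)\le\varepsilon\eta$;*

(ii) *there is a $t$ with $1\le t\eta\le\varepsilon^{-C}$ and $\|t\|_Q\le\varepsilon^{-C}d/s$.*

Thus one empty shell, around any center, forces the whole lattice to lie close to a multiple of an integral lattice.

*Limitations.* Our results do not lower the dimension $9$. For a single fixed form they do not improve the known order in $s$. In particular they leave open the gap problem for ternary forms. Their content is the uniformity.

The proof has three parts:

1. an exponential tilt, which reduces the count to a theta series with no loss in the dimension;
2. a product inequality for that series, followed by integration over level sets;
3. an inverse theorem, which turns one large value of the series into an integral form near a multiple of $Q$.

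Part 2 follows the method of [BG1] and [BG2], with Gaussian weights as in [G]. We also have to capture the true width of a peak, which decreases like $d^{-1/2}$. Part 3 is the principal new step. Successive minima, used for this purpose in [BG2], lose factors exponential in $d$. We use instead an almost-periodicity argument in the spirit of Halász [H], and then a correction step reminiscent of linearity testing [BLR].

Section 2 states the two main results and deduces everything above from them. Section 3 proves the first of them, with the help of Sections 4 and 5. Section 6 proves the second.

The letters $c,C$ denote positive absolute constants, not always the same. We write $\mathrm e(x)=\exp\{2\pi ix\}$. The dual lattice is $L^*$, and $\|w\|$ is the Euclidean distance from $w\in\mathbb R^d$ to $L^*$.

## 2. The main results. Deduction of the results of Section 1

For $s>0$ put

$$\sigma=\frac d{2\pi s},\qquad \nu=\sigma^{d/2}(\det Q)^{1/2},$$

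$$\varphi(t)=\nu\sum_{x\in\mathbb Z^d}\exp\{-\pi(\sigma-it)Q[x-a]\},\qquad \varphi_0(t)=(1-it/\sigma)^{-d/2}.$$

The function $\varphi_0$ is what $\varphi$ becomes when the sum is replaced by an integral.

THEOREM 2.1. *Let $s\ge C_0\,d\eta$ and $T\ge1$. Let $0<\kappa\le\eta$ satisfy $\vartheta(\kappa)\le2^d$, and write*

$$\gamma=\sup_a\ \sup\bigl\{|\varphi(t)|:\ \sqrt{\sigma/\kappa}\le t\le T/\kappa\bigr\}.$$

*Then $\gamma\le3/2$ and*

$$\Delta(s)\ll\sigma\kappa\bigl(T^{-1}+\sigma\kappa+\gamma^{1/20}\log(2T)\bigr)+\bigl(\vartheta(cs/d)-1\bigr). \tag{2.1}$$

THEOREM 2.2. *Let $k\ge k_0$ be an integer, where $k_0$ is absolute, and assume that $\sigma\eta\,k^{24}\log d\le1$. If $|\varphi(t)|\ge1/k$ for some $a$, then*

$$\|Mt\|_Q\le k^{13}\sigma\qquad\text{for some integer } 1\le M\le2k^3.$$

We shall use two bounds for $\vartheta$. Since $\sum x_j^p\le(\sum x_j)^p$ for $x_j\ge0$ and $p\ge1$,

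$$\vartheta(u)-1\le2^{-u/\eta},\qquad u\ge\eta. \tag{2.2}$$

If the eigenvalues of $Q$ are at most $q$, comparison with $Q=qI$ gives

$$\vartheta(u)\le(1+3e^{-\pi u/q})^d,\qquad u\ge q. \tag{2.3}$$

*Proof of Theorem* 1.1. For (1.1), apply (2.1) with $T=1$ and $\kappa=\eta$, and use (2.2). For (1.2), note that (2.3) gives $\vartheta(q)\le2^d$ and $\eta\ll q\log d$. Take $T=1$ and $\kappa=\min\{q;\eta\}$. In the range of (1.2), the last term of (2.1) is $\ll d\exp\{-cs/(qd)\}\ll qd/s$. □

*Proof of Corollary* 1.2. We use the reverse Minkowski theorem of Regev and Stephens-Davidowitz [RS]. It states that if all sublattices of $\Lambda\subset\mathbb R^d$ have determinant at least $1$, then

$$\sum_{m\in\Lambda}\exp\{-100\pi(\log d+2)^2|m|^2\}\le3/2.$$

The dual of a stable lattice is stable, so $\eta\ll\log^2d$. Now apply (1.1) with $s=r^2$. □

*Proof of Theorem* 1.3. Rescale $Q$ so that $\eta=1$.

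The right-hand side of (1.3) is nonincreasing in $s$, so it suffices to bound $\Delta(s)/\sigma$ by it. Let $k\ge0$ be the largest integer with

$$k^{15}<H(s),\qquad \sigma k^{24}\log d\le1.$$

If $k$ is below a large absolute constant, the bound follows from (1.1). Otherwise apply Theorem 2.1 with $\kappa=1$ and $T=k$. We claim that $\gamma\le1/k$.

For $\sqrt\sigma\le t\le1/k$, the estimate (4.8) below gives $|\varphi(t)|\le(18/k)^{9/2}\le1/k$. Suppose that $1/k\le t\le k$ and $|\varphi(t)|\ge1/k$. With $M$ from Theorem 2.2, the number $t'=kMt$ satisfies $1\le t'\le2k^5$ and $\|t'\|_Q\le k^{14}\sigma$. Hence $H(s)\le k^{15}$, a contradiction.

Now (2.1) and (2.2) give $\Delta(s)/\sigma\ll k^{-1/21}$, which proves (1.3).

We turn to (1.4). Write $H=H(s)$, and choose $t$ with $1\le t\le2H$ and $\|t\|_Q\le2Hd/s$. For the rest of the proof, $\sigma$, $\nu$ and $\varphi$ refer to $s_1=s/(KH)$ and $a=0$. For $K\ge8\pi$ we have $\|t\|_Q\le\sigma/2$.

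There is thus a symmetric operator $E$ with $\|E\|_{\rm HS}\le\sigma/2$ such that $t|x|^2-\langle Ex,x\rangle\in\mathbb Z$ for all $x\in L$. Let $e_1,\dots,e_d$ be its eigenvalues. By Poisson summation,

$$\varphi(2t)=\prod_j(1-2ie_j/\sigma)^{-1/2}\sum_{m\in L^*}\exp\{-\pi\langle(\sigma-2iE)^{-1}m,m\rangle\}.$$

The product has modulus at least $e^{-1/4}$. Since $\operatorname{Re}(\sigma-2iE)^{-1}\ge1/(2\sigma)$, the sum differs from $1$ by at most $1/4$, by (2.2). Also $|\varphi_0(2t)|\le1/4$. Hence $|\varphi(2t)-\varphi_0(2t)|\ge1/4$.

Write $N(u)=\operatorname{vol}_{\mathbb Z}E_u$ and $V(u)=\operatorname{vol}E_u$. Integration by parts now gives

$$\frac1H\ll\nu\int_0^\infty|N(u)-V(u)|\,e^{-\pi\sigma u}\,du. \tag{2.4}$$

Put $u_0=C_0d$. For $u\ge u_0$ we have $|N(u)-V(u)|\le2\rho(u)V'(u)$, and $\nu V'(u)e^{-\pi\sigma u}$ is a probability density. We split the integral into three ranges.

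- The range $u\ge s'$ contributes at most $2\rho(s')$.
- By (1.1), the range $u_0\le u\le s'$ contributes $\ll\nu V(s')$.
- The range $u\le u_0$ contributes at most $u_0\nu\,(N(u_0)+V(u_0))\ll d\,\nu V(s')$.

Finally,

$$\nu V(s')=\frac{(\pi\sigma s')^{d/2}}{\Gamma(d/2+1)}\le\Bigl(\frac e{KH}\Bigr)^{d/2}.$$

Thus (2.4) yields $1/H\ll\rho(s')+1/(KH)$, with a constant independent of $K$. A large choice of $K$ proves (1.4). □

*Proof of Corollary* 1.4. Let $u\ge s$, $\delta=10\eta\rho(s)$ and $x=d\eta\rho(s)/u$. Then $0<x\le1/2$ if $C$ is large. Both $\Delta(u)$ and $\Delta(u+\delta)$ are at most $x$, while $\operatorname{vol}E_{u+\delta}\ge(1+5x)\operatorname{vol}E_u$. Since $(1+5x)(1-x)>1+x$, the interval $(u,u+\delta]$ contains a value. This bounds $G(s)$. If (i) fails, then (1.3) forces $H(s)\ll\varepsilon^{-504}$, which gives (ii). □

## 3. Proof of Theorem 2.1

Rescale $Q$ so that $\kappa=1$. Then $\sigma\le\sigma\eta\le1/C_0$. The bound $\gamma\le3/2$ follows from (4.6) below.

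Consider the finite measure

$$\mu=\nu\sum_{x\in\mathbb Z^d}e^{-\pi\sigma Q[x-a]}\,\delta_{Q[x-a]},$$

and the gamma distribution $\mu_0$ with shape $d/2$ and rate $\pi\sigma$. The integrals of $e^{\pi itu}$ against these measures are $\varphi(t)$ and $\varphi_0(t)$. The density of $\mu_0$ is $\ll\sigma/\sqrt d$.

Let $g(v)=e^{\pi\sigma v}$ for $v\le0$, and $g(v)=0$ for $v>0$. Then

$$\int g(u-s)\,\mu(du)=\nu e^{-d/2}\operatorname{vol}_{\mathbb Z}(E_s+a),$$

$$\int g(u-s)\,\mu_0(du)=\nu e^{-d/2}\operatorname{vol}E_s=\frac{(d/2e)^{d/2}}{\Gamma(d/2+1)}\gg d^{-1/2}.$$

Fix a probability density $w(v)\ll(1+|v|)^{-4}$ whose Fourier transform $\int w(v)e^{\pi itv}dv$ vanishes for $|t|\ge1$. Fix also an integrable function $w_1$, with the same spectral property, such that $w_1(v)\ge\int_{|x|\ge|v|}w(x)\,dx$. A multiple of the sum of two suitably shifted Fejér kernels will do. Put $w_T(v)=Tw(Tv)$. Then

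$$|g*w_T-g|(v)\le \int w_1\bigl(T(v-x)\bigr)\,|dg|(x)\overset{\rm def}=r(v).$$

Since $g$ has total variation $2$, we have $\int r\ll1/T$. The functions $g*w_T\pm r$ enclose $g$. Their Fourier transforms vanish for $|t|\ge T$ and are $\ll|\sigma+it|^{-1}$ elsewhere. Fourier inversion therefore gives

$$\Delta(s)\ll\frac\sigma T+\sup_a\sqrt d\int_0^T\frac{|\varphi(t)-\varphi_0(t)|}{|\sigma+it|}\,dt. \tag{3.1}$$

Put $A=64^{18}$, and take $C_0$ large in terms of $A$. We split the integral at $A\sigma$ and $\sqrt\sigma$. Write $z=\sigma-it$.

*The range $t\le A\sigma$.* By (4.5), this range contributes at most

$$\Bigl(\vartheta\Bigl(\frac1{(1+A^2)\sigma}\Bigr)-1\Bigr)\sqrt d\int_0^\infty(1+x^2)^{-d/4}dx\ll\vartheta(cs/d)-1.$$

*The range $A\sigma\le t\le\sqrt\sigma$.* Here $\sigma/|z|^2\ge1/2$. By (4.5) and (4.3),

$$|\varphi(t)-\varphi_0(t)|\le32^d\sigma^2(\sigma/t)^{d/2-4}.$$

Since $d/2-4\ge d/18$, the contribution is $\ll\sqrt d\,32^dA^{-d/18}\sigma^2\ll\sigma^2$.

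*The range $\sqrt\sigma\le t\le T$.* The function $\varphi_0$ contributes $\ll\sigma^{d/4}\le\sigma^2$. Cut the range into intervals $I\subset[t,2t]$ with $t=2^j\sqrt\sigma$. By Lemma 5.1, the contribution of $\varphi$ on $I$ is $\ll\sigma\gamma_I^{1/10}$, where $\gamma_I=\sup_I|\varphi|$. We have $\gamma_I\le\gamma$, and (4.8) gives $\gamma_I\ll\min\{1;t\}^{9/2}$. Hence

$$\sum_I\gamma_I^{1/10}\ll\gamma^{1/20}\sum_I\min\{1;t\}^{9/40}\ll\gamma^{1/20}\log(2T).$$

Inserting the three bounds in (3.1) proves (2.1). □

## 4. Bounds for the theta series

For $u>0$ let $D_u$ be the probability measure on $L$ with weights proportional to $\exp\{-\pi|h|^2/u\}$. By Poisson summation, its characteristic function is

$$f_u(w)\overset{\rm def}=\int\mathrm e(\langle h,w\rangle)\,D_u(dh)=\frac1{\vartheta(u)}\sum_{m\in L^*}e^{-\pi u|m+w|^2}\in(0,1]. \tag{4.1}$$

In particular, a Gaussian sum over a lattice does not increase when the lattice is shifted.

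LEMMA 4.1. *If $\vartheta(1)\le2^d$, then*

$$\vartheta(u)\le2^d\max\{1;\,u^{-d/2}\},\qquad u>0, \tag{4.2}$$

$$\vartheta(u)-1\le32^d\,u^{-2},\qquad u\ge1/2. \tag{4.3}$$

*Proof.* The function $\vartheta$ decreases, and $u^{d/2}\vartheta(u)$ increases by Poisson summation. This gives (4.2), and hence (4.3) for $u\le1$.

Let $\lambda$ be the length of a shortest nonzero vector of $L^*$. Then $2^d\ge\sum_{n\in\mathbb Z}e^{-\pi n^2\lambda^2}\ge1/\lambda$. So for $u\ge1$ we have $\vartheta(u)-1\le2^d\exp\{-\pi4^{-d}(u-1)\}$, which implies (4.3). □

The next lemma is a Gaussian form of the basic inequality of [BG1]. It has no constant that grows with $d$.

LEMMA 4.2. *Let $\zeta=2\sigma-i(t-t')$ and $u=2\sigma/|\zeta|^2$. Then*

$$|\varphi(t)\varphi(t')|\le\vartheta(2/\sigma)\,\vartheta(u)\Bigl(\frac{2\sigma}{|\zeta|}\Bigr)^{d/2}\int f_u\Bigl(\frac{t+t'}2\,h\Bigr)D_{2/\sigma}(dh). \tag{4.4}$$

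*Moreover, with $z=\sigma-it$,*

$$|\varphi(t)-\varphi_0(t)|\le(\sigma/|z|)^{d/2}\bigl(\vartheta(\sigma/|z|^2)-1\bigr), \tag{4.5}$$

$$|\varphi(t)|\le\varphi(0)\le\vartheta(1/\sigma). \tag{4.6}$$

*Proof.* The last two bounds come directly from Poisson summation.

For (4.4), write $\varphi(t)\overline{\varphi(t')}$ as a sum over $x,y$ in one translate of $L$. Put $h=x-y\in L$ and $w=(x+y)/2$. Up to a unimodular factor depending only on $h$, the summand is

$$\nu^2\,e^{-\pi\sigma|h|^2/2}\,e^{-\pi\zeta|w|^2}\,\mathrm e(\langle w,\xi\rangle),\qquad \xi=(t+t')h/2.$$

For fixed $h$, the point $w$ runs over a translate of $L$. By Poisson summation, the sum over $w$ of the last two factors has modulus at most

$$(\det Q)^{-1/2}|\zeta|^{-d/2}\vartheta(u)f_u(\xi).$$

It remains to use $\sum_{h\in L}e^{-\pi\sigma|h|^2/2}=(\det Q)^{-1/2}(2/\sigma)^{d/2}\vartheta(2/\sigma)$. □

Assume now the normalization of Section 3, and let $\tau=|t-t'|>0$. Combine Lemma 4.2 with (4.2) and with $2\sigma\le\sigma/\tau+\tau$. This gives

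$$|\varphi(t)\varphi(t')|\le\bigl(9(\sigma/\tau+\tau)\bigr)^{d/2}, \tag{4.7}$$

$$|\varphi(t)|\le(18t)^{d/2},\qquad t\ge\sqrt\sigma. \tag{4.8}$$

If $\tau\le A\sigma$, then $u\ge\eta$ in (4.4), and we obtain the sharper bound

$$|\varphi(t)\varphi(t')|\le\frac94\Bigl(1+\frac{\tau^2}{4\sigma^2}\Bigr)^{-d/4}. \tag{4.9}$$

## 5. Integration over the large frequencies

LEMMA 5.1. *In the setting of Section 3, let $t\ge\sqrt\sigma$, let $I\subset[t,2t]$ be an interval, and put $\gamma_I=\sup_I|\varphi|$. Then*

$$\frac{\sqrt d}t\int_I|\varphi(x)|\,dx\ll\sigma\gamma_I^{1/10}.$$

*Proof.* For $0<v\le\gamma_I\le3/2$, let $B_v=\{x\in I:|\varphi(x)|\ge v\}$. By (4.7), the distance $\tau$ between two points of $B_v$ satisfies

$$\tau\le18\sigma v^{-4/d}\qquad\text{or}\qquad\tau\ge v^{4/d}/18. \tag{5.1}$$

We claim that the first alternative improves to

$$\tau\ll\ell(v)\overset{\rm def}=\sigma d^{-1/2}v^{-4/d}\sqrt{\log(2/v)}. \tag{5.2}$$

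If $18v^{-4/d}>A$, then $\log(1/v)\gg d$, and (5.2) is immediate. Otherwise (4.9) applies and gives

$$\tau^2\le4\sigma^2\bigl((3/2v)^{8/d}-1\bigr).$$

Now (5.2) follows from $e^x-1\le xe^x$.

Cut $I$ into $\mathcal O(1+tv^{-4/d})$ pieces shorter than $v^{4/d}/18$. By (5.1) and (5.2), each piece meets $B_v$ in a set of diameter $\ll\ell(v)$.

Next, $v^{4/d}\ll t$. This is clear for $t\ge1$, and for $t\le1$ it follows from (4.8), which gives $v^{4/d}\le(36t)^2$. Therefore $B_v$ has measure $\ll tv^{-4/d}\ell(v)$. Integrating in $v$ and using $d\ge9$, we get

$$\frac{\sqrt d}t\int_I|\varphi|\ll\sigma\int_0^{\gamma_I}v^{-8/9}\sqrt{\log(2/v)}\,dv\ll\sigma\gamma_I^{1/10}.\qquad\square$$

## 6. Large theta sums and integral forms

In this section $Q$ is scaled so that $\eta=1$. Since $\vartheta(1)=3/2$, every nonzero vector of $L^*$ is longer than $1/2$. Hence

$$\|w\|=|w|,\qquad\text{for } |w|\le1/4. \tag{6.1}$$

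From (4.1) we also get

$$f_u(w)\le\tfrac32\exp\{-\pi(u-1)\|w\|^2\},\qquad u\ge1. \tag{6.2}$$

We need three properties of the measure $D=D_{32}$. The first goes back to Banaszczyk [Ba].

LEMMA 6.1. *Let $h$ have distribution $D$.*

(i) *$\mathbf E\exp\{c\langle h,w\rangle^2\}\le2$ for $|w|\le1$.*

(ii) *Every proper subgroup of $L$ has $D$-measure at most $2/3$.*

(iii) *For every linear operator $E$, the inequality $|Eh|\ge c\|E\|_{\rm HS}$ holds with probability at least $c$.*

*Proof.* Complete the square and use the remark after (4.1). This gives $\mathbf E\exp\{2\pi\langle h,w\rangle\}\le\exp\{32\pi|w|^2\}$ for all $w$, which implies (i).

By (6.2), $f_{32}(w)\le1/3$ whenever $\|w\|\ge1/8$. A proper subgroup is annihilated by a character $\mathrm e(\langle\cdot,w\rangle)$ with $w\notin L^*$. By (6.1), after doubling $w$ repeatedly we may assume that $\|w\|\ge1/8$. The subgroup then has measure at most $(1+f_{32}(w))/2\le2/3$. This is (ii).

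For $|w|=1/8$ we have $2\pi^2\,\mathbf E\langle h,w\rangle^2\ge1-f_{32}(w)\ge2/3$. Hence $\mathbf E|Eh|^2\gg\|E\|_{\rm HS}^2$. By (i) and Minkowski's inequality, $\mathbf E|Eh|^4\ll\|E\|_{\rm HS}^4$. The Paley–Zygmund inequality gives (iii). □

*Proof of Theorem* 2.2. Put

$$R=\sigma^{-1/2}\ge k^{12}\sqrt{\log d},\qquad r=k/R,\qquad n=k^3.$$

*Step 1: almost periods.* Let $y$ have distribution $D_{2R^2}$, and let $Y$ be the event $\|ty\|\le r$. Inequality (4.4) with $t'=t$ gives $\mathbf E f_{R^2/2}(ty)\ge4/(9k^2)$. Outside $Y$ the integrand is at most $\frac32e^{-k^2}$, by (6.2). Hence

$$\mathbf P(Y)\ge1/(3k^2).$$

For $h\in L$ define

$$\omega(h)=\Bigl(\mathbf E\bigl[\,|\mathrm e(t\langle h,y\rangle)-1|^2\ \big|\ Y\bigr]\Bigr)^{1/2}.$$

Then $\omega(-h)=\omega(h)$ and $\omega(h+h')\le\omega(h)+\omega(h')$.

On $Y$ we can write $ty\equiv\delta(y)\pmod{L^*}$ with $|\delta(y)|\le r$. Consequently $\omega(h)^2\le4\pi^2\,\mathbf E[\langle h,\delta(y)\rangle^2\mid Y]$. Jensen's inequality and Lemma 6.1(i) give

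$$D\{h:\omega(h)>xr\}\le2e^{-cx^2},\qquad x>0. \tag{6.3}$$

We claim:

$$\text{if }\omega(h_1),\dots,\omega(h_n)\le1/2,\ \text{ then }\|t(h_i-h_j)\|\le r\text{ for some }i\ne j. \tag{6.4}$$

Indeed, conditionally on $Y$, the sum $\sum_i\mathrm e(t\langle h_i,y\rangle)$ has $L^2$-norm at least $n/2$. Taking the unconditional second moment, we find

$$\sum_{i,j}f_{2R^2}\bigl(t(h_i-h_j)\bigr)\ge\frac{n^2}{12k^2}=\frac{nk}{12}.$$

If (6.4) failed, then (6.2) would bound the left side by $n+\frac32n^2e^{-k^2}$. This is impossible for large $k$.

*Step 2: a common denominator.* Suppose that $\omega(h)\le1/(2n)$. Applying (6.4) to $0,h,\dots,(n-1)h$, we find $1\le j<n$ with $\|jth\|\le r$. Thus $th$ lies within $r$ of a point $\chi(h)\in\mathbb R^d/L^*$ of order less than $n$.

A signed sum of three points of order less than $n$ is either zero or at distance at least $1/(2n^3)$ from zero. Since $1/(2n^3)>3r$, it follows that:

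- the point $\chi(h)$ is unique, and $\chi(-h)=-\chi(h)$;
- $\chi(h+h')=\chi(h)+\chi(h')$ whenever all three terms are defined;
- by (6.4), $\chi$ takes fewer than $n$ values.

Let $S=\{\chi(h):\omega(h)\le1/(2n^2)\}$. This set is symmetric and contains $0$. Its iterated sumsets $S\subset2S\subset\dots\subset nS$ consist of values of $\chi$. So two consecutive ones coincide, and $S$ generates a group of some order $M<n$. Therefore

$$\omega(h)\le\frac1{2n^2}\quad\Longrightarrow\quad\|Mth\|\le Mr\le\frac{k^4}R. \tag{6.5}$$

*Step 3: rounding is linear.* For $h$ as in (6.5), write

$$Mth=b(h)+\beta(h),\qquad b(h)\in L^*,\quad|\beta(h)|\le k^4/R.$$

From now on, let $h$ and $y$ be independent, both with distribution $D$. When $b(h)$ and $b(y)$ are both defined,

$$\langle b(h),y\rangle-\langle h,b(y)\rangle=\langle h,\beta(y)\rangle-\langle\beta(h),y\rangle.$$

The left side is an integer. It therefore vanishes if both terms on the right have modulus below $1/2$.

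By (6.3), the probability that $b(h)$ is undefined is at most $2\exp\{-cR^2/k^{14}\}$. By Lemma 6.1(i), given $h$, the probability that $|\langle\beta(h),y\rangle|\ge1/2$ is at most $2\exp\{-cR^2/k^8\}$. The same bounds hold with $h$ and $y$ exchanged. Since $R^2\ge k^{24}\log d$, the identity

$$\langle b(h),y\rangle=\langle h,b(y)\rangle \tag{6.6}$$

is meaningful and true with probability at least $1-d^{-2k}$.

Call $h$ *good* if (6.6) holds for a set of $y$ of measure at least $1-d^{-k}$. By Markov's inequality, the good vectors have measure at least $1-d^{-k}$. By Lemma 6.1(ii) they generate $L$, so they contain a basis $h_1,\dots,h_d$ of $\mathbb R^d$. Define a linear operator $B$ by

$$\langle h_i,By\rangle=\langle b(h_i),y\rangle,\qquad 1\le i\le d,\quad y\in\mathbb R^d.$$

By (6.6), we have $By=b(y)$ for all $y$ outside a set of measure $d^{1-k}$. In particular, the subgroup $\{y\in L:By\in L^*\}$ has measure above $2/3$. Lemma 6.1(ii) now shows that $BL\subset L^*$.

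*Step 4: the size of the error.* Let $E=MtI-B$. By Step 3 and (6.3), with probability at least $1-d^{1-k}-2e^{-ck^2}$ we have both

$$|Ey|\le k^4/R\qquad\text{and}\qquad\omega(y)\le kr.$$

Fix such a $y$, and let $J$ be the integer part of $R/(2k^8)$. For $1\le j\le J$ we have $\omega(jy)\le1/(2n^2)$. Since $By\in L^*$, the implication (6.5) gives $\|jEy\|\le k^4/R$.

As $2k^4/R\le1/4$, induction on $j$ together with (6.1) turns this into $|jEy|\le k^4/R$. Taking $j=J$, we obtain

$$|Ey|\le4k^{12}/R^2.$$

For $k_0$ large, this event meets the event of Lemma 6.1(iii). Hence $\|E\|_{\rm HS}\ll k^{12}\sigma$.

Finally, $BL\subset L^*$ means that the matrix $Q^{1/2}BQ^{1/2}$ is integral. Adding its transpose gives a symmetric integer matrix, and so

$$\|2Mt\|_Q\le2\|E\|_{\rm HS}\le k^{13}\sigma.$$

Since $2M\le2k^3$, the theorem follows. □
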